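\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\hh}{{\mathbb H}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Vv}{{\mathcal V}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\MH}{M_{\rm Hod}}
\newcommand{\MDH}{M_{\rm DH}}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
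\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}

\title[Twistor geometry of wild harmonic bundles]{The twistor geometry of wild harmonic bundles on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Deligne--Hitchin twistor space for meromorphic connections of any rank and any irregular type on a curve. Every irreducible wild harmonic bundle gives a preferred section, along which the relative tangent bundle is a mixed twistor structure. No genericity is assumed. We then determine which neighbouring real sections solve Hitchin's equations: the residue of a section is an initial value for Nahm's equations, and the section is harmonic exactly when the Nahm flow exists for all later time. For a multiplicity-free KMS spectrum this condition is empty. In that case the wild nonabelian Hodge correspondence is real analytic jointly in the bundle, the weights, the residues, the irregular type and the curve.
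\end{abstract}

\maketitle

\section{Introduction}

Solutions of Hitchin's equations on a compact Riemann surface \cite{Hitchin} can be recovered from holomorphic data, as sections of a twistor space which Deligne built out of $\lambda$-connections. Simpson has carried part of this picture over to tame harmonic bundles on an open curve \cite{weighttwo,tgps,tsl}, with the aim of seeing the parabolic weights come out of the twistor geometry.

This paper treats all wild harmonic bundles on a curve, and it includes the passage from sections back to harmonic bundles. We recall the compact and tame cases first. The results are stated in \S\ref{results}.

\subsection{The compact case}

Deligne glues the moduli space of $\lambda$-connections on a compact curve to that of the conjugate curve, by the Riemann--Hilbert correspondence \cite{hfnac}. The result is a space $\MDH\to\pp^1$ with an antiholomorphic involution $\sigma$ over $\lambda\mapsto-\bar\lambda^{-1}$. Call a holomorphic section \emph{real} if it is $\sigma$-invariant. Three facts make $\MDH$ a twistor space.
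\begin{itemize}
\item[(A)] An irreducible harmonic bundle $(E,\db,\theta,h)$ gives a real section $\lambda\mapsto(\db+\lambda\theta^\dagger,\lambda\partial+\theta)$, called \emph{preferred}.
\item[(B)] The normal bundle of a preferred section has weight $1$, that is, it is a sum of copies of $\Oo(1)$.
\item[(C)] A real section close to a preferred one is preferred.
\end{itemize}
Closeness is needed in (C), since there are other real sections \cite{BHR,HH}.

\subsection{Tame harmonic bundles and the weight two property}

At a puncture, a tame harmonic bundle has a \emph{KMS spectrum}, made of pairs $u=(a,\alpha)\in\rr\times\cc$. The parabolic weight and the eigenvalue of the residue at $\lambda$ are \cite{Mochizuki,Sabbah}
\begin{equation}\label{kms}
\fp(\lambda,u)=a+2\re(\lambda\bar\alpha),\qquad
\fe(\lambda,u)=\alpha-a\lambda-\bar\alpha\lambda^2 .
\end{equation}
Simpson observed that the polynomials $\fe(\lambda,u)$ are the real sections of $\Oo(2)$ \cite{weighttwo}. He constructed $\MDH$ and proved (A), together with a form of (B) involving weights $0,1,2$, in rank two \cite{tgps} and then in any rank \cite{tsl}. Those papers assume that the KMS elements are distinct and that the spectral curve is irreducible. Bakker, Brunebarbe and Tsimerman \cite{BBT} treat quasi-unipotent local monodromy, in any dimension.

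On an open curve, (C) is no longer a formal consequence of compactness. A section gives a bundle on $\pp^1$ for each point of the curve, and all these bundles must remain trivial as the point runs into a puncture.

\subsection{The wild case}\label{results}

Let $Y$ be a compact connected Riemann surface, $D\subset Y$ a nonempty finite set, and $x\in X:=Y-D$. A harmonic bundle on $X$ is \emph{wild} if the characteristic polynomial of $\theta$ is meromorphic on $Y$. Two difficulties are added to those of \cite{tgps}. The Stokes directions turn with $\lambda$ and all meet at $\lambda=0$. Also, a repeated KMS element allows a nilpotent residue, and may split under deformation. We shall see that (C) is false in general for the second reason, and we shall find the statement that replaces it.

A \emph{formal type} lists, at each puncture, some polar parts $\fa_i$ and multiplicities $m_i$. The $\fa_i$ may be ramified and may be repeated. A \emph{marking} of a wild harmonic bundle is an enumeration of its irregular values and KMS elements by pairs $(\fa_i,u_i)$, with $m_i$ the multiplicity of the pair. Every wild harmonic bundle has one.

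A real section of our twistor space gives, for each $w\in X$, a bundle $\Vv_w$ on $\pp^1$ with a hermitian pairing. The section is \emph{pure at $w$} if $\Vv_w$ is trivial. At the punctures it gives \emph{residual bundles} $V_i(t)$ of rank $m_i$, depending on $t\in\rr$, with pairings and with residues $R_i:V_i(t)\to V_i(t)\otimes\Oo(2)$. Such a bundle is \emph{positive} if it is trivial and the form on its global sections is positive definite. We call the section \emph{calibrated} if each $R_i$ has a single eigenvalue $\fe(\lambda,u_i)$ and the quasi-parabolic structures are ordered as the numbers $\fp(\lambda,u_i)$ prescribe. It is \emph{polarized} if, in addition, the $V_i(t)$ are positive for large $t$. The precise definitions are in \S\ref{dh}.

\begin{theorem}\label{mainsec}
For each formal type there is a complex manifold $\MDH$, in general not Hausdorff, with a submersion to $\pp^1$ and a real structure $\sigma$. It is obtained by glueing moduli spaces of meromorphic $\lambda$-connections on $Y$ and $\overline Y$, framed at $x$, along their Stokes data.

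Irreducible wild harmonic bundles, with a marking of this type and a unitary framing at $x$, correspond bijectively to the polarized sections that are pure at every point of $X$. Every polarized section is pure outside a compact subset of $X$.
\end{theorem}

These are the \emph{preferred sections}. A \emph{mixed twistor structure} \cite{mts} is a bundle on $\pp^1$ with a filtration $W$ such that $W_k/W_{k-1}$ is a sum of copies of $\Oo(k)$.

\begin{theorem}\label{maintan}
Along a preferred section $\rho$, the relative tangent bundle $T_\rho$ is a mixed twistor structure of weights $\geq0$. Weight $0$ is the change of framing, weight $1$ consists of the deformations that preserve the conjugacy classes of the residues, and the weights $\geq 2$ are the deformations of these classes. If the $R_i$ are scalar, only the weights $0,1,2$ occur. The real sections near $\rho$ form a real analytic manifold with tangent space $H^0(T_\rho)^\sigma$.
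\end{theorem}

If $V_i(t_0)$ is positive, then in an orthonormal basis $R_i=\Phi-\lambda A-\lambda^2\Phi^*$ with $A=A^*$. We take $(A,\Phi)$ as the value at $t_0$ of a solution of Nahm's equations
\begin{equation}\label{nahm}
\Phi'=[A,\Phi],\qquad A'=2[\Phi,\Phi^*].
\end{equation}

\begin{theorem}\label{mainnahm}
Let $\rho$ be a preferred section and let $t_0$ be sufficiently large. For all real sections $s$ in a neighbourhood of $\rho$, the following are equivalent.
\begin{enumerate}
\item The section $s$ is pure at every point, so that over $X$ it is the family of $\lambda$-connections of a harmonic bundle.
\item The solutions of \eqref{nahm} determined at $t_0$ by the residues of $s$ exist on all of $[t_0,\infty)$.
\end{enumerate}
Distinct such sections give non-isomorphic framed harmonic bundles. At a puncture, their metrics agree with the direct sum of the rotation invariant metrics given by the Nahm solutions, up to a relative error bounded by a positive power of $|z|$, uniformly in $s$.
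\end{theorem}

Corollary \ref{cone} describes the resulting singularities when the $R_i$ are scalar. In rank one the solutions of \eqref{nahm} are constant, and (C) is restored. Following \cite{Boalch}, a holomorphic family of pointed curves with formal types is \emph{admissible} if the pole orders of the $\fa_i-\fa_j$ are constant.

\begin{theorem}\label{mainan}
Suppose all $m_i=1$.
\begin{enumerate}
\item The polarized sections are open among the real sections, and the preferred sections are open and closed among the polarized ones.
\item Over an admissible family, the irreducible marked wild harmonic bundles form a real analytic manifold, on which the harmonic metric varies real analytically. For each $\lambda\in\cc$, the $\lambda$-connection and the weights $\fp(\lambda,u_i)$ give a local real analytic isomorphism from this manifold to the product of the relative moduli space of unframed $\lambda$-connections with the hyperplane of weights of parabolic degree zero.
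\end{enumerate}
\end{theorem}

\medskip

Here is the relation with earlier work. The wild correspondence on curves is due to Sabbah \cite{SabbahIrr}, Biquard--Boalch \cite{BB} and Mochizuki \cite{Wild}, and hyperk\"ahler metrics for fixed local data are constructed in \cite{BB}. Inaba and Komyo \cite{IK} have constructed moduli spaces of ramified irregular $\lambda$-connections. Kim and Wilkin \cite{KW} proved an analyticity theorem in the weights for tame parabolic Higgs bundles, and twistor lines with small weights are studied in \cite{HHM}.

We use three substantial results: the Riemann--Hilbert--Birkhoff correspondence in families, Mochizuki's prolongation (Theorem \ref{prolong}), and the limit mixed twistor theorem (Theorem \ref{orbit}). Once the space is built, (A) follows quickly from the second of these. Most of our work concerns the converse.

The idea of comparing a twistor structure with a graded model by approximate frames on the $\lambda$-sphere comes from \cite{Dubrovin,HS,TERP}; see also \cite{GMN}. The closest precedent is Mochizuki's reduction of a given wild harmonic bundle to a nilpotent orbit \cite{Wild,TERP}. Our comparison applies to sections not known to be harmonic, and it is uniform while KMS elements split. The description of Nahm's flow by reglueing goes back to Hitchin \cite{Monopoles}. Its solutions on a half-line were studied by Kronheimer and Biquard \cite{Kronheimer,Biquard}, and Gukov and Witten \cite{GW} proposed them as a model for the singularities of Hitchin's moduli space.

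\section{Meromorphic connections}

\subsection{Formal types and moduli spaces}

For $y\in D$, fix a cyclic cover of degree $n_y\geq1$ of a disc around $y$, with group $\Gamma_y$ and a coordinate $z$ such that $z^{n_y}$ is a coordinate on $Y$. A \emph{formal type} of rank $r$ at $y$ consists of a finite $\Gamma_y$-set $I_y$, invariant integers $m_i\geq1$ with sum $r$, and an equivariant map $i\mapsto\fa_i\in z^{-1}\cc[z^{-1}]$. We require that $i$ and $\fa_i$ have the same stabilizer, and write $d_i$ for its order. Local computations take place on the cover. Formal frames are permuted by $\Gamma_y$, and weights and residues are invariant. We usually omit $y$. At a first reading one may take $n_y=d_i=1$.

Matrices are divided into blocks of sizes $m_i$, and a function of $i$, such as $\fa$, is viewed as a block scalar matrix. Grouping the indices with the same $\fa_i$ gives larger blocks, called \emph{polar blocks}. Let $\fg$ be the algebra of equivariant formal Laurent matrices that are diagonal for the polar blocks. Let $\fl\subset\fg$ consist of the constant matrices that are diagonal for the small blocks.

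A \emph{root} is a triple $(i,j,k)\neq(i,i,0)$ with $\fa_i=\fa_j$ and $k\in d_i\zz$. It labels the terms $z^kZ$ with $Z$ in block $(i,j)$. Its \emph{degree} for a vector of real weights $p$ is $k-p_i+p_j$. The hyperplanes on which a root has degree zero divide the space of weights into \emph{alcoves}. For $p$ in an alcove, let $\fg^p_{>0}$ be the part of $\fg$ of positive degree, $\fg^p_{\geq0}=\fl\oplus\fg^p_{>0}$, and $G^p$ the group of units of $\fg^p_{\geq0}$.

An \emph{object} over a base $S$ consists of a function $\lambda$ on $S$, a locally free $\Oo_{S\times Y}(*D)$-module $E$ of rank $r$ with a $\lambda$-connection $\nabla$, a framing at $x$, and the following structure at each puncture. Locally on $S$ we are given, up to the action of $G^p$, a formal frame $\hat v$ such that
\begin{equation}\label{adapted}
\nabla\hat v=\hat v\Bigl(d\fa+(R+B)\frac{dz}{z}\Bigr),\qquad R=\bigoplus R_i\in\fl,\quad B\in\fg^p_{>0}.
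\end{equation}
These frames are called \emph{$p$-adapted}. Projecting their transition matrices to $\fl$ defines a bundle $V=\bigoplus V_i$ on $S$, with frame $\gr\hat v$ and endomorphism $R$. A \emph{morphism} is a meromorphic map commuting with the connections, whose formal matrix lies in $\fg^p_{\geq0}$. It need not respect the framings. An object is \emph{simple} if its fibres have only scalar endomorphisms.

Put $\Lambda=z\,d\fa/dz$. On an off-diagonal polar block the operator
\begin{equation}\label{offdiag}
\lambda z\partial_z+\ad(\Lambda+R+B)
\end{equation}
is bijective on formal Laurent series, for every $\lambda$, because the scalar $\ad\Lambda$ has a pole and dominates the other terms.

\begin{proposition}\label{moduli}
Simple objects have a fine moduli space $M^p$. It is a complex manifold, possibly not Hausdorff, and $\lambda:M^p\to\cc$ is a submersion.
\end{proposition}

\begin{proof}
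The vectors $z^{\lceil p_i\rceil}\hat v_i$ span a lattice independent of $\hat v$. Thus an object gives a vector bundle on the orbifold curve with isotropy groups $\Gamma_y$, with a $\lambda$-connection of bounded pole order. Such pairs form an algebraic stack, locally of finite type. Let $L$ be large. By the bijectivity of \eqref{offdiag}, it is a closed algebraic condition on a frame modulo $z^L$ that it lift to a frame satisfying \eqref{adapted}, and two lifts differ by $G^p$. Dividing by the finite dimensional quotient of $G^p$ that acts, we find that objects form an algebraic stack.

Simplicity is open, and framed simple objects have no automorphisms, so we obtain an algebraic space. Morphisms between two families are represented by the linear space of a coherent sheaf, which is cyclic near a point where the two simple objects are isomorphic. Hence the diagonal is an immersion, and there is an associated analytic space. Smoothness is proved, independently of what comes between, in Lemma \ref{deflem}.
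\end{proof}

\subsection{Changing the alcove}

A root $(i,j,k)$ is \emph{resonant} at a point if $Z\mapsto k\lambda Z+R_iZ-ZR_j$ is not invertible.

\begin{lemma}\label{walls}
Let $\Omega$ be a finite set of alcoves containing that of $p$, and suppose that the roots whose sign varies on $\Omega$ are nonresonant at $m\in M^p$. Then near $m$ there is a $p$-adapted frame with $B\in\fg^{p'}_{>0}$ for all $p'\in\Omega$. The transition matrix between two such frames, and the matrix of any endomorphism, lie in $\fg^{p'}_{\geq0}$ for all $p'\in\Omega$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the finite set of roots of varying sign that are positive for $p$. The gauge transformation $1+z^kZ$ changes $B$ by $z^k(k\lambda Z+R_iZ-ZR_j)$ plus terms of higher $p$-degree. We can therefore remove the components of $B$ along $\mathcal S$, in order of increasing degree.

A transition matrix or endomorphism $g$ satisfies
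$$\lambda z\partial_zg+(R+B)g-g(\tilde R+\tilde B)=0,$$
with $\tilde R_i$ conjugate to $R_i$. Write $g=g_1+g_2$, with $g_1$ in the algebra $\bigcap\fg^{p'}_{\geq0}$ and $g_2$ supported on $\mathcal S$. The terms coming from $g_1$ have no component along $\mathcal S$. So a term $z^kZ$ of $g_2$ of lowest degree satisfies $k\lambda Z+R_iZ-Z\tilde R_j=0$, and $g_2=0$.
\end{proof}

The lemma identifies the open subsets of $M^p$ and $M^{p'}$ on which no root separating $p$ from $p'$ is resonant. Applied to three alcoves, it gives the cocycle condition. Let $\MH$ be the manifold obtained by glueing all the $M^p$.

Shifts $\hat v_i\mapsto z^{d_i}\hat v_i$ and relabellings of the indices act globally on $\MH$ and permute the charts. Seen in a single chart they are only partially defined, and they correspond to the Hecke-gauge operations of \cite{tgps,tsl}. We do not divide by this action; this is why our harmonic bundles carry markings.

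\subsection{Riemann--Hilbert correspondence}

Let $\MH^\circ$ be the open subset where $\lambda\neq0$ and where, for each $i$, any two eigenvalues of $R_i/\lambda$ are at distance less than $1/r$. When all $m_i=1$, this is just the condition $\lambda\neq0$. On $\overline Y$ we use the coordinate $\bar z$, the polar parts $\bar\fa_i$, and the parameter $\mu=1/\lambda$.

We use the Riemann--Hilbert--Birkhoff correspondence in the following form \cite{Malgrange}, \cite[Chapters 3 and 4]{Wild}. For $\lambda\neq0$, holomorphic families of meromorphic $\lambda$-connections with a formal decomposition of polar parts $\fa_i$ are equivalent to families of local systems with Stokes filtrations, ordered by the growth of the $e^{-\fa_i/\lambda}$. The formal completion corresponds to the associated graded local system. A flat splitting of the filtration over a small sector lifts a formal frame, whose connection matrix is convergent, to a holomorphic frame with the same connection matrix. The lift is asymptotic to the formal frame, locally uniformly in the parameters.

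Fix $m\in\MH^\circ$. The resonant roots at $m$ generate an equivalence relation on the indices. Along a simple cycle of resonant roots, the sum of the integers $k$ has absolute value less than $1$, so it vanishes. Hence there are $k_i\in d_i\zz$ such that every resonant root is of the form $(i,j,k_j-k_i)$. Put $K=\bigoplus k_i$. Since $\lambda\neq0$, the other roots are all nonresonant on one neighbourhood of $m$. Removing them from $B$ as in Lemma \ref{walls} gives a \emph{normal} frame:
\begin{equation}\label{normal}
\nabla(\hat vz^{-K})=\hat vz^{-K}\Bigl(d\fa+\lambda\Theta\frac{dz}{z}\Bigr).
\end{equation}
Here $\Theta$ is independent of $z$ and preserves the equivalence classes. It is triangular for the order of the numbers $p_i+k_i$, with diagonal blocks $R_i/\lambda-k_i$. By the same lemma, two normal frames differ by $z^{-K}gz^K$, with $g$ a constant matrix of the same triangular shape. The lifts $v$ of normal frames will be called \emph{sectorial frames}.

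\begin{proposition}\label{glue}
There is an isomorphism $m\mapsto m^\dagger$ from $\MH^\circ(Y)$ to $\MH^\circ(\overline Y)$, over $\mu=1/\lambda$, preserving the framed local system and its Stokes filtrations. It satisfies $R^\dagger/\mu=-R/\lambda$, and corresponding sectorial frames are related by
\begin{equation}\label{transition}
v^\dagger=v\,e^{\lambda\bar\fa-\fa/\lambda}\,z^{-K}|z|^{-2\Theta}\bar z^{-K}.
\end{equation}
\end{proposition}

\begin{proof}
For any polar part $\fb$ we have $\re(\bar\fb/\mu)=|\lambda|^2\re(\fb/\lambda)$. The two curves therefore have the same notion of Stokes filtration. On $\overline Y$, take the formal connection \eqref{normal} with
$$K^\dagger=-K,\qquad\Theta^\dagger=-\Theta,\qquad p^\dagger=p+2K.$$
Its frame is $p^\dagger$-adapted, since $p^\dagger+K^\dagger=p+K$. The formal solutions $\hat vz^{-K}e^{-\fa/\lambda}z^{-\Theta}$ and $\hat v^\dagger\bar z^{K}e^{-\bar\fa/\mu}\bar z^{\Theta}$ have the same monodromy. Identifying them, and applying the correspondence, defines $m^\dagger$ and gives \eqref{transition}.

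A change of normal frame by $z^{-K}gz^K$ changes $\hat v^\dagger$ by $\bar z^Kg\bar z^{-K}\in G^{p^\dagger}$. Adding a constant to $K$ on an equivalence class leaves $\hat v^\dagger$ unchanged. The resonant roots of $m^\dagger$ are the $(i,j,-k)$ with $(i,j,k)$ resonant at $m$, and the $p^\dagger$-degree of the first is the $p$-degree of the second. Thus other choices of $K$ or of the chart move $p^\dagger$ only across nonresonant walls, and $m^\dagger$ is well defined. The choices made at $m$ remain valid nearby, so the map is holomorphic. Endomorphisms also have the form $z^{-K}gz^K$, so simplicity is preserved. The construction is symmetric in $Y$ and $\overline Y$, which gives the inverse.
\end{proof}

If no root is resonant at $m$, then $B=0$ in a normal frame, and $R$ is given by a logarithm of the formal monodromy. Near such a point, an object is determined by $\lambda$ and its framed Stokes filtered local system.

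\subsection{The Deligne--Hitchin twistor space and preferred sections}\label{dh}

Define $\MDH$ by glueing $\MH(Y)$ to $\MH(\overline Y)$ with Proposition \ref{glue}. The conjugate dual of an object of $M^p$ is an object on $\overline Y$ with parameter $\mu=-\bar\lambda$, weights $-p$ and matrix $d\bar\fa+(R+B)^*d\bar z/\bar z$. This operation sends $(K,\Theta,p)$ to $(-K,-\Theta^*,-p)$, so it commutes with the glueing. It defines $\sigma$.

The fibres $E_w$ at $w\in X$ glue to a bundle $\Vv_w$ on $\MDH$. For $t\in\rr$, the rule $\gr\hat v^\dagger=\gr\hat v\cdot e^{2tR/\lambda}$ defines the residual bundle $V(t)=\bigoplus V_i(t)$. The residue is a map $V(t)\to V(t)\otimes\Oo(2)$, since $R=-\lambda^2R^\dagger$. We use the same letters for the pullbacks by a section. Along a real section, the fibres at $\lambda$ and $-\bar\lambda^{-1}$ are conjugate dual. This gives the pairings.

If a real section is pure everywhere, the resulting forms on $H^0(\Vv_w)$ are nondegenerate. The framing makes the form positive at $x$, so it is positive at every point. The section is then a polarized variation of pure twistor structure, which is the same as a harmonic bundle with fibres $H^0(\Vv_w)$ \cite{mts}.

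Fix $u=(u_i)=(a_i,\alpha_i)$ such that $u_i-u_j\neq(k,0)$ for every root $(i,j,k)$. Put $u^\dagger=(-a,\bar\alpha)$, $t=-\log|z|$, and
$$N=R-\fe(\lambda,u),\qquad \psi=e^{\lambda\bar\fa}|z|^{a+2\lambda\bar\alpha},\qquad \psi^\dagger=e^{\mu\fa}|z|^{-a+2\mu\alpha}.$$
The map \eqref{kms} is a linear bijection taking $(k,0)$ to $(k,-k\lambda)$. So if $N$ is nilpotent, a root of degree zero for $\fp(\lambda,u)$ is nonresonant.

A point of $\MH$ over $\lambda$ is \emph{calibrated} for $u$ if $N$ is nilpotent and the point lies in $M^p$ for every alcove whose closure contains $\fp(\lambda,u)$. For a point of $M^p$, the second condition says that every resonant root has the same sign at $p$ as at $\fp(\lambda,u)$. Near a calibrated point we always use frames adapted to all these alcoves; normal frames are of this kind. Then $B$ has positive degree for $\fp(\lambda,u)$. By Lemma \ref{walls}, so does the part of a transition matrix outside $\fl$. A real section is \emph{calibrated} if, for some $u$, its values at all $|\lambda|\leq1$ are calibrated for $u$. It is \emph{polarized} if also $V(t)$ is positive for all large $t$.

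\begin{lemma}\label{equator}
If $m$ is calibrated for $u$ and lies over $\lambda\neq0$, then $m^\dagger$ is calibrated for $u^\dagger$. For some $\epsilon>0$, uniformly near $m$,
$$v^\dagger\psi^\dagger=v\psi\,\bigl(e^{2tN/\lambda}+O(|z|^\epsilon)\bigr).$$
\end{lemma}

\begin{proof}
Write $\fp_i=\fp(\lambda,u_i)$ and $\fp_i^\dagger=\fp(\mu,u_i^\dagger)$. The number $c=\fe(\lambda,u_i)/\lambda-k_i$ depends only on the class of $i$. From \eqref{kms},
$$\fe(\mu,u_i^\dagger)/\mu=-\fe(\lambda,u_i)/\lambda,\qquad\fp^\dagger_i=\fp_i+2k_i+2\re c.$$
So corresponding resonant roots have the same degree for $\fp$ and $\fp^\dagger$, as they do for $p$ and $p^\dagger$. This proves the first claim.

The factors $\psi,\psi^\dagger$ cancel the exponential in \eqref{transition}, and the diagonal blocks become $e^{2tN/\lambda}$. Any other block $(i,j)$ vanishes unless $(i,j,k_j-k_i)$ is resonant at $m$ and positive. Near $m$, it is then bounded by $C|z|^{b-\eta}$ with $\eta$ as small as we wish, where
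$$b=-\fp_i-k_i-2\re c-k_j+\fp_j^\dagger=k_j-k_i-\fp_i+\fp_j>0.\qedhere$$
\end{proof}

Call a quantity \emph{slow} if it is $O(|z|^{-\eta})$ for every $\eta>0$. At $\lambda=0$ the polar decomposition converges (see Lemma \ref{split}), and a sectorial frame will mean a convergent adapted frame.

\begin{lemma}\label{slow}
Consider two points calibrated for $u$ over the same $\lambda$. A map $g$ between their restrictions to $X$, commuting with the $\lambda$-connections, is a morphism if and only if it is slow in the frames $v\psi$.
\end{lemma}

\begin{proof}
Let $\lambda\neq0$, and consider an off-diagonal polar block, with $\fb=\fa_i-\fa_j$. In the frames $v\psi$, this block of $g$ is, up to powers of $|z|$, a solution of a regular singular equation multiplied by a scalar of modulus
\begin{equation}\label{stokes}
\exp\bigl(-(1+|\lambda|^2)\re(\fb/\lambda)\bigr).
\end{equation}
Hence $g$ has polynomial growth in these frames exactly when it preserves the Stokes filtrations, that is, when it is meromorphic. The off-diagonal blocks are then exponentially small. At $\lambda=0$ they vanish, and again polynomial growth means that $g$ is meromorphic.

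In both cases, $g$ is slow exactly when its formal matrix has only terms of degree $\geq0$ for $\fp(\lambda,u)$. Roots of degree zero are nonresonant, so they cannot occur, by the equation in the proof of Lemma \ref{walls}.
\end{proof}

A metric on $E|_X$ is \emph{compatible} with a calibrated point if the Gram matrix of $v\psi$ and its inverse are slow. By the lemma, this does not depend on $v$. In our notation, Mochizuki's prolongation theorem reads as follows.

\begin{theorem}[Mochizuki {\cite[Chapters 7, 8, 11 and 13]{Wild}}]\label{prolong}
Given a wild harmonic bundle on $X$, there are a formal type and a vector $u$ as above with the following properties. The family $(\db+\lambda\theta^\dagger,\lambda\partial+\theta)$ extends to a meromorphic family over $\cc\times Y$. Near each $\lambda_0$ it has formal frames \eqref{adapted}, with $N$ nilpotent and $B$ of positive degree for $\fp(\lambda_0,u)$. The harmonic metric is compatible with each member. If the harmonic bundle is irreducible, each member is simple.
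\end{theorem}

The family is the one denoted $\mathcal{QE}$ in \cite{Wild}; see also \cite[\S6]{TERP}. Its sectorial frames are $e^{-\bar\lambda\fa}$ times those of the extension $\mathcal{PE}^\lambda$ defined by growth of the metric. So compatibility is the weak norm estimate for $\mathcal{PE}^\lambda$, and simplicity follows from its stability. A \emph{marking} is a choice of the formal type and of $u$ in this theorem. For given covers, it is unique up to relabelling and shifts $u_i\mapsto u_i+(k,0)$ with $k\in d_i\zz$.

\begin{proposition}\label{pref}
An irreducible marked wild harmonic bundle with a unitary framing gives a calibrated real section of $\MDH$, which is pure everywhere and from which it can be recovered.
\end{proposition}

\begin{proof}
Theorem \ref{prolong} gives local sections of $\MH$. By Lemma \ref{slow} they agree on overlaps, and define $\rho:\cc\to\MH(Y)$. For $\lambda\neq0$, the metric $h$ identifies the flat connection $\partial+\db+\lambda^{-1}\theta+\lambda\theta^\dagger$ with the conjugate dual of the one at $-\bar\lambda^{-1}$. Thus $\rho(\lambda)^\dagger$ and $\sigma\rho(-\bar\lambda^{-1})$ have the same framed flat bundle on $X$. Both are calibrated for $u^\dagger$ and compatible with $h$, the first by Lemma \ref{equator} and the second by duality. By Lemma \ref{slow} they are equal. So $\rho$ extends to a real section, with $\Vv_w=E_w\otimes\Oo_{\pp^1}$ and pairing $h$.
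\end{proof}

We call this the \emph{preferred section} of the harmonic bundle.

\section{Real sections near a puncture}

Fix a real section $\rho$, calibrated for $u$. We consider real sections $s$ close to $\rho$ in the compact-open topology. We keep the same $u$ in the definition of $N$ and $\psi$, so $N$ need not be nilpotent along $s$.

The image of $\rho$ has a Hausdorff neighbourhood. Indeed, cover $\pp^1$ by finitely many closed discs, each sent by $\rho$ into a coordinate chart, and take the points which lie in the chart of every disc containing their image in $\pp^1$.

\subsection{Nahm's equations}

Let $\Delta_+\ni0$ and $\Delta_-\ni\infty$ be closed discs slightly larger than the two hemispheres. Multiply $\gr\hat v$ by $|z|^{a+2\lambda\bar\alpha}$ and $\gr\hat v^\dagger$ by $|z|^{-a+2\mu\alpha}$. This respects the pairing, and it identifies the sections of $V(t)$ with pairs $(f_+,f_-)$ of sections of $V(0)$ over $\Delta_\pm$ such that
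$$f_+=e^{2tN/\lambda}f_-.$$
We use this description from now on. We measure $f_\pm$ with fixed continuous norms, independent of $t$. Primes denote derivatives in $t$.

\begin{lemma}\label{nahmlem}
Suppose $V(t_0)$ is positive. In an orthonormal basis write $N=\Phi-\lambda A-\lambda^2\Phi^*$, and put $|N|^2=|A|^2+2|\Phi|^2$.
\begin{enumerate}
\item $V(t)$ remains positive exactly as long as the solution of \eqref{nahm} exists. That solution is the matrix of $N$ in the orthonormal bases $F=(F_+,F_-)$ given by
\begin{equation}\label{frames}
F_+'=-F_+(A+2\lambda\Phi^*),\qquad F_-'=F_-(A-2\Phi/\lambda).
\end{equation}
\item If the solution exists on $[t_0,\infty)$, then $|N|$ is nonincreasing. If moreover $N$ is nilpotent, then $|N|\to0$ and $F^{\pm1}$ are slow.
\item If $N$ is nilpotent and nonzero, and $|N|'\geq0$ at $t_0$, then $|\Phi|$ blows up at a finite later time.
\end{enumerate}
\end{lemma}

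\begin{proof}
Reality says that $N^\dagger(-\bar\lambda)=N(\lambda)^*$, where $N^\dagger(\mu)=-\mu^2N(1/\mu)$. This gives the form of $N$, with $A=A^*$. For any smooth family of bases, $F_+^{-1}F_+'-F_-^{-1}F_-'=2N/\lambda$. By Liouville's theorem \eqref{frames} holds up to a common matrix independent of $\lambda$. For orthonormal bases this matrix is skew-hermitian, and a unitary change of basis removes it. Then $N'=[N,F_+^{-1}F_+']$, which is \eqref{nahm}. Conversely, given a solution of \eqref{nahm}, the linear equations \eqref{frames} produce orthonormal bases.

Put $q=|\Phi|^2$. The characteristic polynomial of $N(\lambda)$ is conserved. In particular so is $|A|^2-2q=|N|^2-4q$, a coefficient of $\tr N^2$. Also
$$q''=4|[\Phi,\Phi^*]|^2+4|[A,\Phi]|^2\geq c(q-q_0)^2,$$
where $c>0$ and $q_0$ is the sum of the squared moduli of the eigenvalues of $\Phi$. The last inequality is the standard bound for the departure of a matrix from normality. If $q>q_0$ and $q'\geq0$ at some time, then $q$ blows up in finite time. A solution on a half-line therefore has $q$ nonincreasing, with limit $q_0$. In the nilpotent case $q_0=0$ and $|N|^2=4q$. This proves (2) and (3).
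\end{proof}

Everything here is diagonal in $i$. Replacing $N$ by $R$ adds constant scalars to each block, which does not affect \eqref{nahm}. The bundles $V_i(t)$ are the twistor fibres of the connection with matrix $R_i\,dz/z$. Where they are positive, they define a rotation invariant harmonic bundle, which we call the \emph{model}.

\subsection{Splitting near $\lambda=0$}

We need flat splittings on sectors that reach $\lambda=0$. Statements of this kind are in \cite[Chapter 3]{Wild}; we prove the one we use.

\begin{lemma}\label{split}
Let $\hat v$ be an adapted frame near a point of $\MH$ over $\lambda=0$, and let $L$ be large. There is a convergent frame $v_0=\hat v(1+O(z^L))$ which is adapted over $\lambda=0$ and has the following property. Any two directions in the $z$-plane and the $\lambda$-plane lie in small sectors on which there is a holomorphic matrix $Q=O(\lambda z^L)$ such that the polar blocks of $v_0(1+Q)$ span $\nabla$-invariant subbundles. The matrix $Q$ is holomorphic, and the bounds are uniform, in the remaining parameters.
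\end{lemma}

\begin{proof}
We may lose a fixed amount in $L$. After multiplying the $\hat v_i$ by powers of $z$, we may assume that $R+B$ has no pole. In a high truncation of $\hat v$, the connection matrix is $(\Lambda+J+P)\,dz/z$, with $J$ bounded and diagonal for the polar blocks, and $P=O(z^L)$ off-diagonal. An off-diagonal $Q$ gives the required splitting if
\begin{equation}\label{riccati}
\lambda z\partial_zQ+[\Lambda+J,Q]=-P-(PQ)_{\rm off}+Q(PQ)_{\rm diag}.
\end{equation}
At $\lambda=0$ the operator on the left has a bounded inverse on a small disc, and iteration gives a holomorphic solution $O(z^L)$. Extend it independently of $\lambda$, using that $\lambda$ is a submersion, and let $v_0$ be the corrected frame. Now $P=O(\lambda z^L)$. It remains to find, on sectors, a right inverse of the left side of \eqref{riccati} that is bounded independently of $\lambda$ for the norm $\sup|z^{-L}Q|$. Iteration then finishes the proof.

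Put $\zeta=-\log z$, and absorb the weight $z^L$ into the bounded term. On one polar block the linear equation is
$$\lambda\partial_\zeta Q=b\,e^{\ell\zeta}(1+o(1))\,Q+f,\qquad b\neq0,\ \ell\geq1,$$
where $o(1)$ is an operator. Work in the convex domain
$$|\im(\zeta-\zeta_0)|\leq\min\bigl(c_2,\,c_1\re(\zeta-\zeta_0)\bigr).$$
Here $\im\zeta_0$ is given by the chosen direction, $c_2\ll c_1\ll1$, the opening of the $\lambda$-sector is much smaller than $c_2$, and $\re\zeta_0$ is large. We reach each point by a path whose unit tangent $\tau$ satisfies
$$\re(\tau be^{\ell\zeta}/\lambda)\leq-c\,|be^{\ell\zeta}/\lambda|$$
for a fixed $c>0$. The choice depends on $\re(be^{\ell\zeta}/\lambda)$ in the two central directions. If it is negative, take the segment from $\zeta_0$. If it is positive, come horizontally from infinity. If it is zero, come from infinity along the edge where it is positive, then leave that edge leftwards along a segment of slope $\pm c_1$. On this last segment the tilt contributes about $-c_1|be^{\ell\zeta}/\lambda|$, which dominates the error of relative size $O(c_2)$.

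Homogeneous solutions decay along these paths at a rate at least $1/|\lambda|$. Variation of constants gives $|Q|\leq\sup|f|$. The result is the solution of the differential equation that vanishes at $\zeta_0$, in the first case, or is bounded at the chosen end, in the others. So it is holomorphic in $\zeta$ and in the parameters.
\end{proof}

\subsection{Comparison with the residual bundle}

\begin{proposition}\label{compare}
There is $\epsilon>0$ such that, for all real sections $s$ near $\rho$ and all small $z$, there is a continuous isomorphism $\phi:V(t)\to\Vv_z$ over $\pp^1$, smooth over $\cc^*$, with
$$\phi^{-1}\db_\lambda\phi=O(|z|^\epsilon).$$
It preserves the pairings up to $O(|z|^\epsilon)$. These bounds are uniform in $s$, $z$ and $\lambda$. At $\lambda=0$ it sends $\gr\hat v$ to $v_0|z|^a$. Near $\rho(\lambda)$, for each fixed $0<|\lambda|\leq1$, it sends $\gr\hat v$ to $v\psi(1+o(1))$, with $v$ a sectorial frame.
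\end{proposition}

\begin{proof}
By compactness it suffices to treat $z$ near a fixed direction.

\emph{Local maps.} Cover $0<|\lambda|\leq1$ by finitely many small sectors at $0$ and small discs. Over a sector use the frame $v=v_0(1+Q)$ of Lemma \ref{split}, and over a disc use a sectorial frame $v$. These are defined on a neighbourhood of the corresponding part of $\rho$. Take the sets small enough that the underlying formal frames are adapted to all alcoves adjacent to $\fp(\lambda,u)$, for every $\lambda$ in their closures. Let $\phi_\nu$ be the holomorphic map $\gr\hat v\mapsto v\psi$. On the other hemisphere use the conjugate duals of these maps, so that the pairing is respected exactly. We claim that on overlaps
\begin{equation}\label{cocycle}
\phi_\nu^{-1}\phi_{\nu'}=1+O\bigl(|z|^\epsilon\min(|\lambda|,|\lambda|^{-1})\bigr).
\end{equation}

\emph{Overlaps within a hemisphere.} Let the two frames be $v$ and $vg$. The matrix $g$ agrees with the formal transition matrix to a high order in $z$. Conjugation by $\psi$ turns a term of degree $d$ for $\fp(\lambda,u)$ into a term of size $|z|^d$. So the diagonal polar blocks of $\psi^{-1}g\psi$ are the transition matrix of $V$ plus $O(|z|^\epsilon)$.

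An off-diagonal polar block of $g$, with $\fb=\fa_i-\fa_j$, vanishes to high order and satisfies a homogeneous equation with dominant term $d\fb/\lambda$. If the leading term of $\fb/\lambda$ has negative real part on some ray of the common $z$-sector, nonzero solutions grow exponentially on that ray, so the block is zero. Otherwise $\re(\fb/\lambda)\geq0$ on a slightly smaller sector, for all $z$ smaller than a uniform bound. Conjugation by $\psi$ then multiplies the block by a fixed power of $|z|$ and by
$$|e^{-\lambda\bar\fb}|=e^{-|\lambda|^2\re(\fb/\lambda)}\leq1,$$
so it remains small. For two sectors at $0$ we start from $g=1+O(\lambda z^L)$, and the same argument gives the additional factor $|\lambda|$.

\emph{Overlaps between hemispheres.} Near any point of the closure of such an overlap, compare the two maps with those given by $v$ and $v^\dagger$ at that point. Use the previous step and Lemma \ref{equator}. Passing between the norms on $\Delta_+$ and $\Delta_-$ costs a factor $|e^{\pm2tN/\lambda}|$. Since $N$ is nilpotent along $\rho$, this is $O(|z|^{-\eta})$ for $s$ near $\rho$, with $\eta$ as small as we wish. After decreasing $\epsilon$, \eqref{cocycle} follows.

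Finally put $\phi=\sum\chi_\nu\phi_\nu$, for a partition of unity on $\cc^*$ which depends only on $\arg\lambda$ near $0$ and $\infty$. Near $0$ we have $\db\chi_\nu=O(1/|\lambda|)$, which is compensated by \eqref{cocycle}, and the $\phi_\nu$ have a common limit. The same holds at $\infty$.
\end{proof}

The estimate \eqref{cocycle} holds on a neighbourhood of $\rho$ in $\MDH$. By Cauchy's inequality it also holds for derivatives along the fibres over $\pp^1$. We decrease $\epsilon$ so that it is less than every positive degree for the weights $a$.

\begin{lemma}\label{perturb}
Suppose $V(t)$ has a global frame $F$ with bounded Gram matrix and with $F^{\pm1}=O(|z|^{-\epsilon/4})$. If $z$ is small, depending only on these bounds, then $\Vv_z$ has a global frame $\phi F(1+O(|z|^{\epsilon/2}))$, and the Gram matrices differ by $O(|z|^{\epsilon/2})$. The same holds with the two bundles exchanged, the norms being transported by $\phi$.
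\end{lemma}

\begin{proof}
In the frame $\phi F$ the holomorphic structure is $\db+\omega$, with $\omega=O(|z|^{\epsilon/2})$. On $\pp^1$, $\db$ has a bounded right inverse from bounded forms to continuous functions. A Neumann series solves $\db g+\omega g=0$ with $g=1+O(|z|^{\epsilon/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainsec}]
Let $\rho$ be polarized. By Lemma \ref{nahmlem}, $V(t)$ has orthonormal frames that are slow, with slow inverses. By Lemma \ref{perturb}, $\rho$ is pure near the punctures, and the metric there is compatible with $\rho(\lambda)$ for $|\lambda|\leq1$.

Suppose that $\rho$ is pure everywhere. We get a wild harmonic bundle, with marking $u$ by compatibility at $\lambda=0$. A projection onto a direct summand would be an endomorphism by Lemma \ref{slow}, so the bundle is irreducible. By the same lemma its preferred section equals $\rho$ for $|\lambda|\leq1$, and hence everywhere by reality.

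In view of Proposition \ref{pref}, it remains to prove that a preferred section is polarized. As $N$ is nilpotent, $V(0)$ has a filtration by subbundles that $N$ lowers. Use $e^{2t\chi N/\lambda}$, with $\chi$ a cut-off function, to identify $V(t)$ with $V(0)$ carrying an operator $\db+t\omega$, where $\omega$ lowers the filtration. This changes norms by powers of $t$. Choose enough points $\lambda_1,\dots,\lambda_n$ in the unit disc that no nonzero holomorphic section of a graded piece vanishes at all of them. The elliptic estimate on each graded piece, and induction, give
$$\sup|F|\leq Ct^{C}\Bigl(\sup|\db F|+\sum_j|F(\lambda_j)|\Bigr)$$
for sections $F$ of $V(t)$ and large $t$.

Apply this to $F=\phi^{-1}f$, with $f$ an orthonormal basis of $H^0(\Vv_z)$. We have $|\db F|\leq C|z|^\epsilon|F|$, and the $F(\lambda_j)$ are slow by compatibility. Hence $F$ is slow, uniformly in $\lambda$. The pairing of $F(\lambda)$ with $F(-\bar\lambda^{-1})$ is $1+o(1)$, so $F^{-1}$ is slow too. By Lemma \ref{perturb}, $V(t)$ is positive for large $t$.
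\end{proof}

\subsection{Which real sections are harmonic}

We use a standard inequality \cite[\S4]{hbnc}. Let $h$ be a harmonic metric on a Higgs bundle or a flat bundle, let $h_0$ be any other metric, and let $G(h_0)$ be its failure to satisfy the harmonic equation. Then
\begin{equation}\label{maxp}
\Delta\log\tr\bigl((h_0^{-1}h)^{\pm1}\bigr)\geq-C|G(h_0)|_{h_0}.
\end{equation}
Likewise, $\log|f|_h$ is subharmonic for every flat section $f$ of a harmonic bundle.

\begin{proof}[Proof of Theorem \ref{mainnahm}]
Choose $\delta>0$ so that $|N|\leq\delta$ forces the coefficients in \eqref{frames} to have norm at most $\epsilon/4$ on $\Delta_\pm$. Take $t_0$ so large that, along $\rho$, $V(t)$ is positive and $|N|<\delta/2$ for $t\geq t_0$. For $s$ near $\rho$, the bundle $V(t_0)$ is positive, it has uniformly bounded orthonormal frames, and $|N(t_0)|<\delta$. As long as $|N|\leq\delta$, we have
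\begin{equation}\label{growth}
F^{\pm1}=O(e^{\epsilon t/4})=O(|z|^{-\epsilon/4}).
\end{equation}

(2)$\Rightarrow$(1). By Lemma \ref{nahmlem}, \eqref{growth} holds for all $t\geq t_0$. By Lemma \ref{perturb}, $s$ is pure on punctured discs independent of $s$. On the compact complement it is pure because it is close to $\rho$. The same lemma, read at $\lambda=0$, gives the asymptotic statement about the metric.

(1)$\Rightarrow$(2). Suppose that sections $s_n\to\rho$ satisfy (1), but that (2) fails for them at a fixed puncture. Let $t_n$ be the first time at which $|N_n|=\delta$. Then $t_n\to\infty$, by continuous dependence on the initial value. Passing to a subsequence, the matrices $N_n(t_n)$ converge to some $N_\infty$ of norm $\delta$. It is nilpotent, because the characteristic polynomials are conserved and tend to that of $\rho$. The Nahm solution $(A_\infty(\tau),\Phi_\infty(\tau))$ starting from $N_\infty$ has $|N|'\geq0$ at $\tau=0$. By Lemma \ref{nahmlem}, it blows up at a finite time $\tau_*>0$.

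Let $V_\infty(\tau)$ be the bundle with transition matrix $e^{2\tau N_\infty/\lambda}$. The family is analytic in $\tau$ and trivial at $0$, so it is trivial outside a discrete set. When it is trivial, let $h_\infty(\tau)$ be the nondegenerate form on its sections, viewed on the fibre at $\lambda=0$. Choose $\tau_1>\tau_*$ with $V_\infty(\tau_1)$ trivial.

Write $|z|=e^{-t_n-\tau}$. On the annulus $0\leq\tau\leq\tau_1$, give the Higgs bundle $s_n(0)$ the frame
$$e_n=v_0|z|^a\,F_{n,+}(t_n)|_{\lambda=0}.$$
In the frames $F_{n,\pm}(t_n)$, the bundles $V_n(t_n+\tau)$ converge to $V_\infty(\tau)$. For each fixed $\tau$ at which the limit is trivial, \eqref{growth} allows us to apply Lemma \ref{perturb}. It shows that the harmonic metric $h_n$, written in the frame $e_n$, converges to $h_\infty(\tau)$ uniformly on that circle.

The metric making $e_n$ orthonormal is flat. In this frame the Higgs field is
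$$d\fa+\bigl(\alpha+\Phi_n(t_n)+o(1)\bigr)\frac{dz}{z},$$
and the bracket commutes with $\fa$. The unbounded term $d\fa$ therefore drops out of $[\theta,\theta^\dagger]$. So the error in Hitchin's equation is bounded for the cylindrical metric, independently of $n$. We have bounds for $h_n^{\pm1}$ on the circles $\tau=0$ and $\tau=\tau_1$. By \eqref{maxp} and the maximum principle, $h_n^{\pm1}$ are uniformly bounded on the whole annulus. Thus $h_\infty(\tau)^{\pm1}$ are bounded for $0\leq\tau<\tau_*$. But $|\Phi_\infty(\tau)|$ is the norm of the fixed matrix $\Phi_\infty(0)$ for $h_\infty(\tau)$. This contradicts the blow-up.

For the injectivity statement, choose $\lambda_0$ on the unit circle such that no root is resonant at $\rho(\lambda_0)$; this excludes a countable set. An isometry between two of the harmonic bundles has polynomial growth in the frames $v\psi$, by \eqref{growth}. By \eqref{stokes} it preserves the Stokes filtrations. So the two sections agree near $\lambda_0$. They lie in a Hausdorff neighbourhood of $\rho$, hence they agree everywhere.
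\end{proof}

\begin{proposition}\label{closed}
A polarized section which is a limit of preferred sections is preferred.
\end{proposition}

\begin{proof}
Let $s_n\to s$. Choose a compact subsurface $X_0\subset X$ such that $s$ is pure outside its interior. The harmonic metrics $h_n$ converge on $\partial X_0$. For $|\lambda|=1$, the flat bundles $s_n(\lambda)$ converge on $X_0$, uniformly in $\lambda$. By \eqref{maxp}, the $h_n$ are uniformly equivalent on $X_0$ to smooth background metrics on these bundles.

For $w\in X_0$, orthonormal bases of $H^0(\Vv_w)$ along $s_n$, and their dual bases, are therefore bounded on $|\lambda|=1$. They are bounded on $\pp^1$, since otherwise a rescaled limit would be a nonzero holomorphic section vanishing on the circle. A subsequence converges to a frame along $s$. So $s$ is pure everywhere, and Theorem \ref{mainsec} applies.
\end{proof}

\section{Tangent spaces and cohomology}

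\subsection{Deformations of meromorphic connections}

At a point of $M^p$, consider the meromorphic de Rham complex of $End(E)$. Let $C_*$ be the subcomplex in which the diagonal polar blocks of the formal expansion lie in $\fg^p_{\geq0}$ in degree $0$, and in $\fg^p_{\geq0}\,dz/z$ in degree $1$. Define $C_!$ in the same way with $\fg^p_{>0}$. There is an exact sequence
\begin{equation}\label{ses}
0\to C_!\to C_*\to\bigoplus_{y\in D}\bigl[\fl\xrightarrow{\ad R}\fl\bigr]\to0 .
\end{equation}

\begin{lemma}\label{deflem}
The spaces $\hh^j(C_*)$ and $\hh^{2-j}(C_!)$ are dual. The map $M^p\to\cc$ is smooth. Its relative tangent space $T$ is an extension of $\hh^1(C_*)$ by $W_0:=End(\cc^r)/\cc$, and there is an exact sequence
\begin{equation}\label{les}
\hh^1(C_!)\to\hh^1(C_*)\to\bigoplus_{y\in D}\coker(\ad R)\to\cc\to0,
\end{equation}
where the map to $\cc$ is $\sum_y n_y^{-1}\tr$.
\end{lemma}

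\begin{proof}
On an off-diagonal polar block, \eqref{offdiag} maps each lattice $z^j\cdot$(standard lattice) bijectively onto another. We can therefore replace both complexes by quasi-isomorphic complexes of vector bundles. The annihilator of $\fg^p_{\geq0}$ under the residue of the trace is $\fg^p_{>0}\,dz/z$. So these replacements can be chosen Serre dual to one another.

A first order deformation consists of a meromorphic change of $\nabla$ and a change of the formal frames modulo $\fg^p_{\geq0}$, such that \eqref{adapted} persists, up to meromorphic gauge transformations. Since \eqref{offdiag} is bijective, these form $\hh^1(C_*)$. The framing adds $W_0$. Local deformations, including those of $\lambda$, are unobstructed, so the obstructions lie in $\hh^2(C_*)=\hh^0(C_!)^*$. By simplicity $\hh^0(C_*)=\cc$. As $D\neq\emptyset$, we have $\hh^0(C_!)=0$. Now \eqref{les} is the long exact sequence of \eqref{ses}, with $\hh^2(C_!)$ dual to the scalars.
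\end{proof}

Let $\rho$ be a preferred section. We use the limit mixed twistor theorem, in the case of a nilpotent orbit.

\begin{theorem}[Simpson, Mochizuki {\cite{mts,Mochizuki}, \cite[\S4]{TERP}}]\label{orbit}
If $N$ is nilpotent and $V_i(t)$ is positive for all large $t$, then the Jordan type of $N$ is constant on $\pp^1$, and its monodromy weight filtration makes $V_i(t)$ a mixed twistor structure.
\end{theorem}

Mixed twistor structures form an abelian category \cite{mts}, and $\ad N:End(V_i)\to End(V_i)\otimes\Oo(2)$ is a morphism in it. By the Lefschetz decomposition, its cokernel has weights $\geq2$. If $N=0$ it is pure of weight $2$. Let $W_1\subset T_\rho$ be the kernel of the variation of the residues. By \eqref{les},
\begin{equation}\label{top}
T_\rho/W_1=\ker\Bigl(\bigoplus_{y\in D}\coker(\ad N)\to\Oo(2)\Bigr).
\end{equation}
This is a mixed twistor structure of weights $\geq2$, and we use it to define $W_k\subset T_\rho$ for $k\geq2$. The bundle $W_0$ is trivial. It remains to study
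$$H:=W_1/W_0,$$
whose fibre is the image of $\hh^1(C_!)\to\hh^1(C_*)$.

\subsection{The weight one piece}

In the tame case, purity of this piece is deduced in \cite{tgps} from the theory of twistor $\mathcal D$-modules. We deduce it from Proposition \ref{compare} and the maximum principle.

\begin{lemma}\label{slope}
The bundle $H$ has degree equal to its rank.
\end{lemma}

\begin{proof}
The map $\hh^1(C_!)\to\hh^1(C_*)$ is skew for the duality of Lemma \ref{deflem}. So, in each chart, $H$ has a holomorphic nondegenerate skew form. To compare these forms we may take $\lambda\neq0$ with no resonant root.

Then $\nabla$ is bijective on $\fg^p_{>0}$, and $\hh^1(C_!)$ is the cohomology of the smooth $End(E)$-valued forms with rapid decay at $D$. By the asymptotic existence theorem \cite{Malgrange}, this is $H^1$ of the sheaf, on the real blow-up of $Y$, of flat endomorphisms that strictly lower the Stokes filtrations along the boundary. This sheaf is the same for $Y$ and $\overline Y$.

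A \v Cech cocycle deforms the Stokes filtered local system and leaves its graded object unchanged. It therefore defines tangent vectors in the two charts which correspond under Proposition \ref{glue}. A partition of unity turns it into a closed form $\omega$, with rapid decay on both curves, which represents both vectors. On $Y$ its Dolbeault representative is $(\omega^{0,1},\lambda\omega^{1,0})$, so the skew form is $\lambda\int_X\tr(\omega_1\wedge\omega_2)$, whatever the alcove. On $\overline Y$ it is $-\mu$ times the same integral. Thus we have a perfect pairing $H\otimes H\to\Oo(2)$.
\end{proof}

\begin{proposition}\label{vanish}
A section of $H$ vanishing at $0$ and $\infty$ is zero.
\end{proposition}

\begin{proof}
We may assume the section is real. Since $H^1(W_0)=0$, it lifts to a real section $\xi$ of $W_1$. This is a first order deformation of $\rho$. The bundles $\Vv_w$ remain trivial, so we get a first order deformation of the harmonic bundle. Since $\xi(0)\in W_0$, the deformation of the unframed object $\rho(0)$ is trivial; fix a trivialization. The variation of the metric is then $h\kappa$, with $\kappa$ self-adjoint. The linearized Hitchin equation gives
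\begin{equation}\label{linear}
\Delta|\kappa|^2=c\,|(\db+\theta)\kappa|^2,\qquad c>0.
\end{equation}

We show that $\kappa$ is bounded. The map $\ad R$ has constant rank and $\xi$ lies in $W_1$. Hence the deformation of $(V,R)$ is trivial over $\Delta_+$. Choose a trivialization that extends the one fixed at $0$, and use its conjugate dual over $\Delta_-$. The variation of the glueing of $V(t)$ is now a section $\gamma$ of $\ker(\ad N)$ on $\Delta_+\cap\Delta_-$, independent of $t$.

For $|\lambda|=1$, $\gamma$ is a flat endomorphism of the model harmonic bundle. So $\log|F_+^{-1}\gamma F_+|$ is convex in $t$, where $F$ is the orthonormal frame of Lemma \ref{nahmlem}. Since $F^{\pm1}$ are slow, this function grows less than linearly, and hence it is nonincreasing. Thus $F_+^{-1}\gamma F_+$ is bounded on the unit circle. Write it as $b_+-b_-$, with $b_\pm$ holomorphic on $\Delta_\pm$ and $b_+(0)=0$. Then $F_\pm b_\pm$ is the variation of a global frame of $V(t)$. It is slow and it vanishes at $\lambda=0$. The variation of the Gram matrix is found by pairing the fibres at $0$ and $\infty$. It is bounded, because $-b_-(\infty)$ is the mean of $F_+^{-1}\gamma F_+$ on the circle.

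Now apply Lemma \ref{perturb} to first order, using the remark that precedes it. We get a global frame $f$ of the deformed $\Vv_z$, whose Gram matrix is $1+o(1)$ and has bounded variation. At $\lambda=0$, the variation of $v_0|z|^a$ in the fixed trivialization is that of $\gr\hat v$ plus terms of positive degree. So the relative variation of $f$ at $\lambda=0$ tends to zero with $z$. This proves that $\kappa$ is bounded.

A bounded subharmonic function on $X$ is constant. By \eqref{linear} and irreducibility, $\kappa$ is a constant scalar. The deformation of the harmonic bundle is therefore trivial. In the frames $f$, the trivialization is independent of $\lambda$, and it is bounded, as we see at $\lambda=0$. For $|\lambda|=1$ it is thus a flat trivialization with polynomial growth in the frames $v\psi$. By \eqref{stokes}, it trivializes the deformation of the Stokes filtrations. Hence $\xi(\lambda)\in W_0$ at each nonresonant point of the circle, and so everywhere.
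\end{proof}

\begin{proof}[Proof of Theorem \ref{maintan}]
By Proposition \ref{vanish}, every line summand of $H$ has degree at most $1$. By Lemma \ref{slope}, they all have degree $1$. With \eqref{top}, this gives the mixed twistor structure. In particular $H^1(T_\rho)=0$. Kodaira's theorem \cite{Kodaira}, applied in a Hausdorff neighbourhood of $\rho$, shows that the nearby sections form a complex manifold with tangent space $H^0(T_\rho)$. The real sections are the fixed points of an antiholomorphic involution.
\end{proof}

Let $\mathcal N_m$ be the cone of trace-free initial values $(A,\Phi)$ of size $m$ for which \eqref{nahm} has a solution on $[0,\infty)$.

\begin{corollary}\label{cone}
Suppose the $R_i$ are scalar along $\rho$. Consider the manifold of real sections near $\rho$, equipped with orthonormal bases of the $V_i(t_0)$. In suitable real analytic coordinates, its harmonic locus is the germ at $0$ of $\rr^d\times\prod_i\mathcal N_{m_i}$, with one factor for each orbit of indices. If some $m_i>1$, there are real sections arbitrarily close to $\rho$ that do not come from harmonic bundles.
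\end{corollary}

\begin{proof}
Since $H^1(W_1)=0$, the map $H^0(T_\rho)\to H^0(T_\rho/W_1)$ is onto. By \eqref{top}, the trace-free parts of the initial values define a submersion. Theorem \ref{mainnahm} gives the first claim. For the second, put
$$A=c\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\Phi=c\begin{pmatrix}0&1\\0&0\end{pmatrix}$$
in a $2\times2$ corner. Then \eqref{nahm} is $c'=2c^2$, which blows up for every initial value $c>0$.
\end{proof}

\subsection{The moduli space of harmonic bundles}

\begin{proof}[Proof of Theorem \ref{mainan}]
When $m_i=1$, the residue of any real section $s$ is $\fe(\lambda,u_i(s))$ for a unique $u_i(s)$, depending continuously on $s$. The alcoves adjacent to a point near $\fp(\lambda,u)$ are among those adjacent to $\fp(\lambda,u)$. By compactness of the unit disc, being calibrated is therefore an open condition. Positivity of the line bundle $V_i(t)$ is open and independent of $t$. So the polarized sections are open. Condition (2) of Theorem \ref{mainnahm} always holds, so the preferred sections are open by Theorem \ref{mainsec}. They are closed among the polarized ones by Proposition \ref{closed}. This proves (1).

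For (2), take the base $S$ of the family to be a small ball around $b_0$, and choose the point $x$ and the coordinates $z$ holomorphically over it. Stokes filtered local systems are locally constant in an admissible family \cite{Boalch}, \cite[Chapter 4]{Wild}. Keeping them and the normal forms \eqref{normal} fixed identifies $\MH^\circ(Y_b)$ with $\MH^\circ(Y_{b_0})$, holomorphically in $b$. We can thus glue $\MH(Y_b)$ to $\MH(\overline{Y_{b'}})$. The result is a complex manifold, smooth over $\pp^1\times S\times\overline S$, with a real structure exchanging $b$ and $b'$. Over the diagonal its fibres are our twistor spaces.

The normal bundle of a preferred section in this manifold is an extension of a trivial bundle by $T_\rho$. By Kodaira's theorem, the nearby real sections form a real analytic manifold, submersive over the diagonal $S$. The estimates of Section 3 are uniform in $b$, since the leading coefficients of the nonzero $\fa_i-\fa_j$ do not vanish. So all these sections are preferred.

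The transition matrix of $\Vv_w$ along the unit circle is real analytic in $w$ and in the section. Birkhoff factorization is analytic on the set of loops defining the trivial bundle. Hence the harmonic metric is real analytic. The space of preferred sections is Hausdorff, because $b$, $u$, the framed monodromy at $\lambda=1$ and the metric are continuous and separate points. The compact group $PU(r)$ acts freely by change of framing. The quotient is the required manifold.

Finally fix $\lambda\in\cc$. The tangent space of this manifold relative to $S$ is $H^0(T_\rho/W_0)^\sigma$. On the weight one piece, evaluation is an isomorphism $H^0(H)^\sigma\to H_\lambda$. On each real section $\fe(\cdot,u)$ of $\Oo(2)$, the pair $(\fp(\lambda,u),\fe(\lambda,u))$ is a complete set of coordinates. The trace relation in \eqref{top} becomes the residue relation at $\lambda$, together with the condition that $\sum_yn_y^{-1}\sum_i\fp(\lambda,u_i)$ be constant, which is the vanishing of the parabolic degree. So the map in the statement has bijective differential, and the inverse function theorem completes the proof.
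\end{proof}

Taking $\lambda=0$ and $\lambda=1$, we conclude that for a multiplicity-free KMS spectrum the wild nonabelian Hodge correspondence and its inverse are real analytic in all their parameters at once.

\end{document}
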